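\documentclass[12pt,notitlepage]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Main Problem}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\calO}{\mathcal O}
\newcommand{\tO}{\widetilde{\mathcal O}}
\newcommand{\calF}{\mathcal F}
\newcommand{\calL}{\mathcal L}
\newcommand{\calI}{\mathcal I}
\newcommand{\calD}{\mathcal D}
\newcommand{\calK}{\mathcal K}
\newcommand{\calA}{\mathcal A}
\newcommand{\calS}{\mathcal S}
\newcommand{\mm}{\mathfrak m}
\newcommand{\bm}{\mathbf m}
\newcommand{\ii}{\mathrm i}
\newcommand{\sq}{^{\otimes2}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}

\title{A counterexample to Saari's conjecture\\ in high dimension}
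\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Saari conjectured that a solution of the Newtonian $n$-body problem with
constant moment of inertia must be a relative equilibrium. We show that this is
false in Euclidean spaces of high dimension, even for equal masses. There is a
dimension $d$ such that, for all large $n$, a system of $n$ equal masses in
$\R^d$ can move forever with constant moment of inertia while its shape changes
periodically.
\end{abstract}

\setlength{\parindent}{0cm}
\setlength{\parskip}{1.5ex}

\section{Introduction}

In a relative equilibrium of the $n$-body problem, the bodies rotate as if they
formed a rigid body. Two questions about these motions have been open for a long
time. The first is how many there are. In the plane, finiteness was proved for
four bodies by Hampton and Moeckel \cite{HM}, and for five bodies with generic
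masses by Albouy and Kaloshin \cite{AK}. For the restricted four-body problem
the exact count is due to Barros and Leandro \cite{BL}, and was derived
analytically by Figueras, Tucker and Zgliczy\'nski \cite{FTZ}.

The second question is how to recognize them. In 1970, Saari \cite{Saari}
conjectured that they are the only solutions with constant moment of inertia.

McCord \cite{McCord} proved this for three equal masses in the plane. Moeckel
proved it for any three masses, first in the plane \cite{Moeckel05} and then in
every $\R^d$ \cite{Moeckel08}. The collinear case is due to Diacu,
P\'erez-Chavela and Santoprete \cite{DPS}. In the planar, circular, restricted
problem, the moment of inertia is replaced by the amended potential, whose
critical points are counted in \cite{FTZ}. That version was proved by Roberts
and Melanson \cite{RM} for two primaries, and recently by Zhou \cite{Zhou} for
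any number of them. Schmah and Stoica \cite{SS} showed that an analogous
statement holds for generic vector fields.

The counterexamples in the literature change the problem. Santoprete
\cite{Santoprete} uses the harmonic potential, and Roberts \cite{Roberts} uses
other power laws or negative masses. To our knowledge, none has been found for
Newton's law with positive masses, in any dimension.

In this paper, we construct one (Theorem~\ref{thm:main}), with all masses equal.
It also refutes, in the same dimension, Saari's homographic conjecture
\cite{DFPS}, which says that a solution with constant configurational measure
keeps its shape. The dimension and the number of bodies are very large, and we
do not estimate them. The conjecture remains open in the plane and in
three-dimensional space.

No computer assistance is needed. We follow Albouy and Chenciner \cite{AC} in
describing motions by Gram matrices, and in letting different directions rotate
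at different frequencies. The other borrowed ingredients are Handelman's theorem
on positive polynomials \cite{Handelman}, applied modulo an ideal in the spirit
of \cite{ET}, Wilson's cyclotomic method from design theory \cite{Wilson}, and
the mutually unbiased bases of \cite{WF}.

\section{Formulating the problem}

Let $q_1,\dots,q_n\in\R^d$ be the positions of bodies with masses $m_i>0$ and
center of mass at the origin, and put $r_{ij}=|q_i-q_j|$. The equations of
motion and the moment of inertia are
\begin{equation}\label{eq:newton}
 \ddot q_i=\sum_{j\ne i}m_j\frac{q_j-q_i}{r_{ij}^3},
 \qquad\qquad \sum_i m_i|q_i|^2 .
\end{equation}
A solution is \emph{rigid} if all the $r_{ij}$ are constant. Every relative
equilibrium is rigid.

\begin{problem}\label{pro:saari}
Is every solution of \eqref{eq:newton} with constant moment of inertia rigid?
\end{problem}

Suppose that the bodies stay on the sphere $2|q|^2=1$. Then
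$2q_i\cdot q_j=1-r_{ij}^2$, and \eqref{eq:newton} is a linear system with
coefficients $m_jr_{ij}^{-3}$. We can therefore look for a solution of a
\emph{linear} system whose Gram matrix and coefficient matrix are linked, entry
by entry, by Newton's law. We do this in three stages.
\begin{enumerate}
\item We find a linear system for which the link holds on average, in the sense
of second moments.
\item We change basis, in a sum of many copies of this system, so that the link
holds for every entry that depends on time.
\item We correct the remaining entries by replacing each point with a cluster of
bodies.
\end{enumerate}

\subsection{The parameter sphere $X$}

The mutual distances will be functions on a small sphere
\[
 X=\{w\in\R^3\colon |w|^2=2\delta w_3\},\qquad 0<\delta\in\Q,
\]
which passes through the origin $o$. Put $\lambda=w_3$. A function of $\lambda$
alone is called \emph{zonal}. Rotations are always about the $w_3$-axis, and
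$D=w_1\partial_2-w_2\partial_1$ is their generator.

Let $\calF$ be the space of germs at $o$ of real semialgebraic functions on
$X\setminus\{o\}$ that tend to $0$ at $o$. Put $Z=\calF\times\calF$, and let
$Z_0\subset Z$ consist of the zonal pairs. To a positive rational function $r$
with $r(o)=1$ we attach
\[
 z(r)=(1-r^2,\;r^{-3}-1)\in Z .
\]

Throughout, spans, tensor products and polynomials are taken \emph{over $\Q$}.
For tensors in $Z\otimes Z$, the sign $\equiv$ means equality modulo
$Z_0\otimes Z_0$. For symmetric tensors, $A\preceq B$ means that $B-A$ is a
finite sum of squares $z\sq=z\otimes z$. Since positive rationals are sums of
rational squares, this says that the matrix of $B-A$ in a basis is positive
semidefinite. The \emph{range} of $\sum z_i\sq$ is the span of the $z_i$.

\subsection{Linear models}

Put $\omega=1/\lambda$, and let $\nu\in\lambda^2\Q[\lambda]$ be a nonzero
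polynomial, to be chosen later. For small $\lambda>0$, let $w(t)$ run around the
circle of height $\lambda$ on $X$ with angular velocity $\nu$. Thus
$\dot f=\nu Df$, and zonal functions are constant in time.

A symmetric matrix $M=(Y,\Omega)$ with entries in $Z$ is a \emph{model} if, for
every small $\lambda>0$, there are vectors $y_i(t)$, $t\in\R$, in some Euclidean
space such that
\begin{equation}\label{eq:model}
 2\,y_i\cdot y_j=Y_{ij}(w(t)),\qquad
 \ddot y_i=\sum_j\Omega_{ij}(w(t))\,y_j-\omega^2y_i .
\end{equation}
Direct sums of models are models. So are rotated and reflected copies of a
model, by shifting and reversing time. For any matrix $M$ with entries in a
vector space we put
\[
 \Cov M=\sum_{i,j}M_{ij}\sq .
\]

\section{General strategy and key results}

Our answer to Main Problem~\ref{pro:saari} is the following.

\begin{theorem}\label{thm:main}
There exist $d$ and $n_0$ such that, for every $n\ge n_0$, the Newtonian problem
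of $n$ equal masses in $\R^d$ has a collision-free solution, defined for all
time, whose moment of inertia is constant and whose mutual distances are
periodic and not all constant.
\end{theorem}

By the Lagrange--Jacobi identity the potential is constant too, and hence so is
the configurational measure. The solution is not homographic, because a
homographic solution with constant moment of inertia is rigid.

The proof rests on two results. The first is analytic.

\begin{theorem}\label{thm:average}
For suitable $\delta$ and $\nu$, there are a model $M$ and positive rational
functions $r_1,\dots,r_m$ on $X$ with $r_k(o)=1$, such that $r_1$ is nonconstant
on every circle of latitude and
\[
 \tr M\in Z_0,\qquad \sum_k z(r_k)\in Z_0,\qquad
 \Cov M\equiv\sum_k z(r_k)\sq .
\]
\end{theorem}

The second is combinatorial. It says that second moments are the only
obstruction to prescribing the entries of a matrix, once we may take many copies
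of it.

\begin{theorem}\label{thm:design}
Let $M\ne0$ be a symmetric matrix of trace zero with entries in a $\Q$-vector
space. Let $p$ be an odd prime, and suppose that
\[
 \Cov M=\sum_{k\in\Z/p}z_k\sq+\sum_l c_l\sq,\qquad \sum_k z_k=0 .
\]
Then there is a symmetric matrix $M'$ over the same space, made of $p\times p$
circulant blocks with zero row sums, such that:
\begin{itemize}
\item[(a)] The diagonal blocks vanish. In every other block, either the rows are
permutations of $(z_k)$, or all entries lie in the span of the $c_l$.
\item[(b)] $M'=\kappa\,U(M\otimes I)U^*$, where $\kappa>0$ and $U$ is a complex
matrix with $U^*U=I$ whose columns sum to zero over each block.
\end{itemize}
\end{theorem}

Sections~\ref{sec:analytic} and~\ref{sec:combinatorial} contain the tools for
these two theorems. All three theorems are proved in Section~\ref{sec:proofs}.

\section{Analytic techniques}\label{sec:analytic}

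\subsection{Three families of models}

For each $k$ we fix real, symmetric, anticommuting matrices
$\Gamma_1,\dots,\Gamma_k$ with $\Gamma_i^2=I$, namely the products
$\sigma_3\otimes\dots\otimes\sigma_3\otimes\sigma_1\otimes I\otimes\dots\otimes I$
of Pauli matrices. They are signed permutation matrices with disjoint supports
and zero diagonal. We write $\Gamma(f)=\sum f_i\Gamma_i$.

\begin{lemma}\label{lem:models}
The following are models, provided their entries lie in $\calF$. Here $f$ is a
column vector of smooth functions.
\begin{itemize}
\item[(a)] The $1\times1$ matrices $(0,g)$ with $g$ arbitrary, and $(c,c')$ with
$c\ge0$ and $c'$ both zonal.
\item[(b)] Let $\rho=|f|>0$, $|Df|$ and $\theta$ be zonal. Take
\[
 Y=\begin{pmatrix}\rho+\Gamma(f)&0\\0&\rho+\Gamma(f)\end{pmatrix},\qquad
 \Omega=\begin{pmatrix}\Omega_1&2\omega \Omega_2\\-2\omega \Omega_2&\Omega_1\end{pmatrix},
\]
\[
 \Omega_1=\frac{\Gamma(\ddot f)}{2\rho}+\frac{|\dot f|^2}{4\rho^2}
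   +\theta\,(\Gamma(f)-\rho),\qquad
 \Omega_2=\frac{\Gamma(\dot f)\Gamma(f)}{2\rho^2}.
\]
The trace is zonal, and the covariance divided by the size of the matrix is
\begin{equation}\label{eq:covb}
 \equiv\sum_i\Big(f_i,\ \theta f_i+\frac{\ddot f_i}{2\rho}\Big)\sq
 +\sum_{i<j}\Big(0,\ \frac{\omega}{\rho^2}(\dot f_if_j-\dot f_jf_i)\Big)\sq .
\end{equation}
\item[(c)] Let $|f|$ be zonal, let $e$ be a constant vector with
$e\cdot f=\lambda$, and let $H$ be a symmetric matrix of functions with $Hf=0$.
Take
\[
 Y=\begin{pmatrix}ff^T&0\\0&\lambda^2\end{pmatrix},\quad
 \Omega=\begin{pmatrix}H+\Omega_3&2\omega\dot f/\lambda\\
   2\omega\dot f^T/\lambda&0\end{pmatrix},\quad
 \Omega_3=\frac{\ddot fe^T+e\ddot f^T}{\lambda}-\frac{f\cdot\ddot f}{\lambda^2}\,ee^T .
\]
\end{itemize}
\end{lemma}

\begin{proof}
We regard $\C^k$ as a real Euclidean space. In (a), take $y=0$, respectively a
uniform circular motion of frequency $\sqrt{\omega^2-c'}$.

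In (b) we have $f\cdot\dot f=0$, so $\Omega_2$ is antisymmetric and
$[\Omega_2,\Gamma(f)]=\Gamma(\dot f)$. Let the columns of $a(0)$ be an
orthonormal basis of the $\rho$-eigenspace of $\Gamma(f)$, and solve
$\dot a=\Omega_2a$. For all $t$ we then have $\Gamma(f)a=\rho a$ and
$2\rho\,aa^T=\rho+\Gamma(f)$. Hence $\dot a=\Gamma(\dot f)a/2\rho$ and
$\ddot a=\Omega_1a$. The rows of $\sqrt\rho\,ae^{\ii\omega t}$, followed by
those of $\ii\sqrt\rho\,ae^{\ii\omega t}$, satisfy \eqref{eq:model}. Formula
\eqref{eq:covb} follows from the orthogonality of $I$, $\Gamma_i$ and
$\Gamma_i\Gamma_j$ $(i<j)$.

In (c) we have $(H+\Omega_3)f=\ddot f$ and $\dot f\cdot f=0$. Take the vectors
$f_ie^{\ii\omega t}/\sqrt2$, followed by $\ii\lambda e^{\ii\omega t}/\sqrt2$.
\end{proof}

The average over all rotations, on polynomials of bounded degree, is a finite
average with positive rational weights over rotations with rational matrices.
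Indeed, rational points are dense on the circle, and $0$ is an interior point of
the convex hull of the trigonometric moment curve. We may assume that one of the
rotations is the identity. We call such an average a \emph{quadrature}.
Composing with $w_2\mapsto-w_2$ gives quadratures for $O(2)$.

\begin{lemma}\label{lem:polynomial}
If $z\in Z$ is a pair of polynomials, then the $O(2)$-average of $z\sq$ is
congruent to a positive rational combination of covariances of models with zonal
trace.
\end{lemma}

\begin{proof}
Write $(w_1+\ii w_2)^j=a_j+\ii b_j$ and $z=z_0+\sum_{j\ge1}(z_ja_j+z_j'b_j)$,
with coefficients in $\Q[\lambda]^2$. The average of $z\sq$ is $z_0\sq$ plus
half the sum of the tensors $(ga_j,ha_j)\sq+(gb_j,hb_j)\sq$, where $(g,h)$ is
$z_j$ or $z'_j$. If $g=0$, use models (a) in pairs of opposite sign. Otherwise
use (b), with $f=(ga_j,gb_j)$ and $\theta=h/g+j^2\nu^2/2\rho$. The last sum in
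\eqref{eq:covb} is then zonal.
\end{proof}

The pairs $z(r)$ are not polynomial. We will approximate their second moment by
a polynomial one, and absorb the error exactly with models (b) and (c). For this
we need a large supply of functions $r$.

\subsection{Units and lists}

Fix a set $S_0$ of $120$ rational points in the open unit ball of $\R^3$. We
require that they lie off the axis at distinct heights, that no four are
coplanar, and that no nonzero polynomial of degree at most $7$ vanishes on all
of them. Below, $S$ is the union of $\{0\}$, $S_0$, and finitely many copies of
$S_0$ under rational rotations. Put
\[
 \ell_s=1-s\cdot w,\qquad u^\alpha=\prod_{s\in S}\ell_s^{\alpha_s},\qquad
 |\alpha|=\tfrac12\sum_s|\alpha_s| ,
\]
where $\alpha$ runs over the lattice $\{\alpha\in\Z^S\colon\sum\alpha_s=0\}$. We
call the $u^\alpha$ \emph{units}, and the $\alpha$ with $|\alpha|=1$
\emph{steps}. Every $\alpha$ is reached from $0$ by a path of $|\alpha|$ steps,
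monotone in each coordinate. Let $T_N$ be the finite set where all
$\alpha_s\ge-N$.

Let $\tO=\Q[w][1/\ell_s\colon s\in S]$, let $\calO$ be its restriction to $X$,
and let $\mm\subset\calO$ be the ideal of $o$. Note that $\lambda\in\mm^2$. Let
$\Lambda_N\subset\calO$ be the span of the $u^\alpha$ with $\alpha\in T_N$. It
consists of the quotients $P/\prod\ell_s^N$ with $\deg P\le N|S|$, so
$\Lambda_N\Lambda_{N'}=\Lambda_{N+N'}$ and $D\Lambda_N\subset\Lambda_{N+1}$. The
symbol $O(1)$ denotes a bound independent of $N$.

\begin{lemma}\label{lem:span}
\begin{itemize}
\item[(a)] For each integer $a$ with $0<|a|\le4$, the $u^{a\alpha}$ span $\tO$.
\item[(b)] For large $N$, the span of the $u^{2\alpha}$ with $\alpha\in T_N$
contains $\Lambda_{2N-O(1)}$, and the span of the $u^{-3\alpha}$ with
$\alpha\in T_N$ contains $\Lambda_{20N}$.
\item[(c)] The span of the pairs $(u^{2\alpha},u^{-3\alpha})$ in
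$\calO\times\calO$ contains $\mm^2\times\{0\}$.
\end{itemize}
\end{lemma}

The proof is in Appendix~\ref{app:units}.

If $w\in\C^3$ and $|\ell_s(w)|=1$ for all $s\in S_0$, then $w=0$. By compactness
we can fix a rational $R>1$ such that
\begin{equation}\label{eq:R}
 R^{-1}\le|\ell_s(w)|\le R\ \text{ for all } s\in S_0
 \quad\Longrightarrow\quad |w|<1/10 .
\end{equation}
We then fix $\delta$ so small that $0<\ell_s/\ell_{s'}<R^{1/5}$ on $X$, for all
$s,s'$ in the unit ball.

Let $\calL$ be the group algebra of the lattice over $\Q$, with basis $[\alpha]$
and norm $\|\sum c_\alpha[\alpha]\|=\sum|c_\alpha|R^{|\alpha|}$. Let $\calL_+$
be the cone of elements with nonnegative coefficients. A \emph{list} is an
element of $\calL_+$ whose coefficients sum to $1$. We view it as the law of a
random unit $r=u^\alpha$, and write $\E$ for the expectation.

Put $\xi(\alpha)=(\partial_1,\partial_2)\log u^\alpha(o)\in\Q^2$. We record some
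data of a unit in the homomorphism
\begin{equation}\label{eq:data}
 \pi[\alpha]=\Big(u^{2\alpha}(1+\xi),\ \ u^{-3\alpha}(1+\xi),\ \ u^{-\alpha},\ \
 u^{4\alpha}(1+\Hess\log u^\alpha)\Big).
\end{equation}
Its target $\calD$ is the product of the rings $\tO\oplus\tO^k$, $k=2,2,0,6$, in
which the second summand has square zero. By Lemma~\ref{lem:span}(a), $\calD$ is
a finitely generated $\calL$-module. We give it the quotient seminorm from a
finite free module. For $f\in\calO$ and $a=2,-3$ we also put
\[
 \|f\|_a=\inf\Big\{\sum|c_\alpha|R^{|\alpha|}\colon
   f=\sum c_\alpha u^{a\alpha}\Big\}.
\]

\begin{lemma}\label{lem:taylor}
In each of these three seminorms, the monomials satisfy
$\|w^{\bm}\|=O(10^{-|\bm|})$, and every element is the limit of its Taylor
polynomials at $0$. For $f\in\calO$ we use the Taylor polynomials of any lift to
$\tO$.
\end{lemma}

\begin{proof}
Multiplication is bounded, so the complexified completion is a Banach algebra.
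Each of its characters is evaluation at a point $w\in\C^3$, and has modulus at
most $R$ on steps. By \eqref{eq:R}, each $w_i$ has spectral radius less than
$1/10$, which gives the first claim. The Taylor coefficients of an element of
$\tO$ are $O(2^{|\bm|})$, so its series converges. Multiplying by the
denominator, which is invertible, identifies the sum.
\end{proof}

\subsection{A positivity criterion}

Elements of $\calO\otimes\calO$ are called \emph{kernels}, and are viewed as
functions of $(w,w')\in X\times X$. Let $J$ be the ideal of the diagonal. It is
generated by the differences $\Delta_i=w_i-w_i'$. We define two ring
homomorphisms from $\calL$ to kernels by
\[
 \calK[\alpha]=u^{2\alpha}\otimes u^{-3\alpha},\qquad
 \calA[\alpha]=u^{2\alpha}\otimes u^{2\alpha},
\]
and let $\calI$ be the ideal of those $\beta\in\calL$ with $\calK\beta=0$ and
$\calA\beta\in J^3$. The next lemma lets us insert any unit into a list without
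changing its class modulo $\calI$.

\begin{lemma}\label{lem:positivity}
There is $G\in\calL_+$, with coefficients at least $1$ at $0$ and at all steps,
such that for every $\alpha$
\[
 R^{|\alpha|}G-[\alpha]\in P_\alpha+\calI\quad\text{for some }P_\alpha\in\calL_+ .
\]
If $\alpha\in T_N$, then $P_\alpha$ is supported in $T_{N+O(1)}$.
\end{lemma}

\begin{proof}
For each step $e$ put $t_e=[e]/(1+[e])$. Consider the ideal of polynomials in
the $t_e$ that lie in $\calI$ after multiplication by a high power of
$\prod_e(1+[e])$. Let $g_1,\dots,g_k$ generate it. Its complex zero set is the
closure of the set of points given by
\[
 [e]=u^{2e}(w)\,u^{-3e}(w')\qquad\text{or}\qquad [e]=u^{4e}(w),
\]
with $w,w'$ on the complexified sphere.

Take a zero in the cube $0\le t_e\le1$ that is a limit of points of the first
kind. We may assume that $w,w'$ converge to points $x,x'$ of the projective
quadric. Homogenize the $\ell_s$. All limits of the $[e]$ lie in $[0,\infty]$,
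so there is $c\ne0$ such that $c\,\ell_s(x)^2\ell_s(\bar x')^3$ is real for all
$s\in S$. This polynomial in $s$ has degree at most $5$, so its coefficients are
real. By unique factorization, $x$ and $x'$ are real. They therefore lie on $X$,
and $[e]<R$ by the choice of $\delta$. The same argument with $\ell_s(x)^4$
treats the second kind.

It follows that $R(1-t_e)-t_e+K\sum g_i^2$ is positive on the cube for large
$K$. By Handelman's theorem \cite{Handelman}, a polynomial that is positive on
the cube is a nonnegative combination of products of the $t_e$ and $1-t_e$. The
coefficients can be taken rational. Clearing denominators, we find that
$G=\prod_e(1+[e])^n$ satisfies $(R-[e])G\in\calL_++\calI$ for all steps $e$,
once $n$ is large.

Now write $(R^{|\alpha|}-[\alpha])G$ as a telescoping sum along a monotone path
from $0$ to $\alpha$, and add $[\alpha](G-1)\in\calL_+$. If $\alpha\in T_N$, the
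path stays in $T_N$.
\end{proof}

\subsection{Balanced lists}

A kernel is \emph{invariant} if it is unchanged when $w$ and $w'$ are rotated
together. A symmetric kernel is \emph{round} if it is congruent to an invariant
polynomial modulo $J^3$. If $\sum f_i\otimes f_i$ is round, then $|f|^2$ and
$|Df|^2$ lie in $\Q[\lambda]$, and the metric $df\cdot df$ is invariant. Hence
\begin{equation}\label{eq:round}
 f\cdot D^2f=-|Df|^2,\qquad df\cdot D^2f=-\tfrac12\,d|Df|^2 .
\end{equation}
A list $\beta$ is \emph{balanced} if $\calA\beta$ is round and $\calK\beta$ is
congruent to some invariant polynomial modulo each of the three ideals $J^2$,
$\mm^2\otimes\calO$ and $\calO\otimes\mm^2$. Products of balanced lists are
balanced.

\begin{lemma}\label{lem:balanced}
For a suitable $S$ there are $c>0$ and balanced lists $\beta_N$, $N\ge1$, all
congruent modulo $\calI$, such that $\beta_N$ is supported in $T_{N+O(1)}$ and
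has coefficient at least $cR^{-2|\alpha|}$ at each $\alpha\in T_N$.
\end{lemma}

\begin{proof}
Begin with $S=\{0\}\cup S_0$. By Lemma~\ref{lem:conductor} in the appendix,
there is $k$ such that $w^{\bm}\calD\subset\pi(\calL)$ for $|\bm|=k$. Write
$\pi G$ as a polynomial plus $\sum_{|\bm|=k}w^{\bm}d_{\bm}$, and replace each
$d_{\bm}$ by a Taylor polynomial of high order. Multiplication by $w^{\bm}$
sends the module generators of $\calD$ into $\pi(\calL)$. So, by
Lemma~\ref{lem:taylor}, the resulting change equals $\pi E$ for some
$E\in\calL$ with $\|E\|\le1/2$. Thus $\pi(G+E)$ is polynomial. By
Lemma~\ref{lem:positivity}, $G+E$ is congruent modulo $\calI$ to an element of
$G/2+\calL_+$.

The kernels of $G+E$ are polynomial modulo the four ideals in the definition of
a balanced list. For $\calO\otimes\mm^2$ and $\mm^2\otimes\calO$ this is read
off from the first two components of \eqref{eq:data}. For $J^2$, use that
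$r(w)^2r(w')^{-3}$ is congruent to $3/r(w')-2/r(w)$. For $J^3$, use that
$2r(w)^2r(w')^2$ is congruent to $r(w)^4+r(w')^4-4r^4(d\log r\cdot\Delta)^2$,
and that
\[
 16\,r^4\,d\log r\otimes d\log r=\Hess r^4-4r^4\Hess\log r .
\]
Normalize, and average with a quadrature of high degree. This gives a balanced
list on a larger set $S$, which we now fix. Its support contains $0$ and the
exponents of all $\ell_s^{\pm1}$. A high power $\beta$ of it is balanced, and
its support contains that of the element $G$ belonging to the new $S$. Put
\[
 \beta_N=\beta+c\sum_{\alpha\in T_N}R^{-2|\alpha|}
   \big([\alpha]+P_\alpha-R^{|\alpha|}G\big).
\]
Since $\sum_\alpha R^{-|\alpha|}<\infty$, this lies in $\calL_+$ for a small
rational $c$ independent of $N$. Its coefficients sum to
$\calK\beta_N(o,o)=1$.
\end{proof}

We will also need to approximate kernels without disturbing their jets.

\begin{lemma}\label{lem:kernels}
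Let $\mathfrak a=\mm^2\otimes\mm^2$. If $F\in\mathfrak a$ is congruent to a
polynomial modulo $J^k$, then $F$ is the sum of a polynomial in $\mathfrak a$
and an element of $\mathfrak aJ^k$.
\end{lemma}

\begin{proof}
Write $F=P+F_1$ with $P$ polynomial and $F_1\in J^k$. Let $1-E$ be a denominator
of $F$, with $E(o,o)=0$. The only common zero of $\mathfrak a$ and $J$ is
$(o,o)$. So $E^n=a+b$ for some $n$ and some polynomials $a\in\mathfrak a$,
$b\in J^k$. Then $F=\big((1-E^n)F+aP\big)+(aF_1+bF)$.
\end{proof}

\section{Combinatorial techniques}\label{sec:combinatorial}

In this section $M$ and $p$ are as in Theorem~\ref{thm:design}. Let $V$ be the
span of the entries of $M$, which is the range of $\Cov M$. Put
$\zeta=e^{2\pi\ii/p}$ and $V_\zeta=V\otimes\Q(\zeta)$.

A Hermitian matrix $N$ over $V_\zeta$ is \emph{admissible} if its diagonal is
zero and there is a rational $\kappa>0$ such that every Galois conjugate of $N$
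has the form $\kappa U(M\otimes I)U^*$, with $U$ complex and $U^*U=I$. We call
its indices vertices, and the pairs with nonzero entry edges.

Admissible matrices exist. Take the entries $\tr(P^TMP')$, where $P$ and $P'$
run over the signed permutation matrices. These form a tight frame in the space
of matrices, and the diagonal entries are $\tr M=0$.

We use the following theorem of Wilson \cite{Wilson}. Given $n$ and $k$, let
$q\equiv1\pmod k$ be a sufficiently large prime power, and assign to each pair
$1\le i<j\le n$ a coset of the subgroup of index $k$ in $\F_q^*$. Then there are
$a_1,\dots,a_n\in\F_q$ with every $a_j-a_i$ in its assigned coset.

\subsection{Three operations}

Let $\calS$ be the $\Q$-vector space generated by symbols $\langle z\rangle$,
$z\in V_\zeta$, subject to
\[
 \langle\zeta z\rangle=\langle\bar z\rangle=\langle z\rangle,\qquad
 \langle tz\rangle=t^2\langle z\rangle\quad(t\in\Q).
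\]
It has one basis element for each class of nonzero vectors under these
operations. Let $\calS_+$ be the cone generated by the symbols. The
\emph{profile} of $N$ is $\sum_{i,j}\langle N_{ij}\rangle\in\calS_+$.

\begin{lemma}\label{lem:operations}
Let $N$ be admissible.
\begin{itemize}
\item[(a)] Given a positive integer $m_e$ for each edge $e$, there is an
admissible matrix in which each entry $N_e$ is replaced by a block with entries
in $\{0,\pm m_eN_e\}$. The profile of this block is $\langle N_e\rangle$ times a
factor independent of $e$.
\item[(b)] Given a sign $\epsilon_e$ for each edge, there is an admissible
matrix in which each $N_e$ is replaced by a block with entries of the form
$\epsilon_e\zeta^aN_e$.
\item[(c)] Orient the edges and suppose that they are partitioned into pairs
$\{e,e'\}$. There is an admissible matrix with profile proportional to
$\sum_{\{e,e'\}}\big(\langle N_e+N_{e'}\rangle+\langle N_e-N_{e'}\rangle\big)$.
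\end{itemize}
\end{lemma}

\begin{proof}
In (a) and (b) we replace $N_{ij}$ by $N_{ij}B_iB_j^*$, where $B_i^*B_i=I$, and
then multiply the whole matrix by a positive rational number.

(a) First consider one edge $e$, with $m=m_e$. At its two ends take
$B_i=(\Gamma_1+\dots+\Gamma_m)/\sqrt m$. At every other vertex take a column of
$m$ identity matrices, divided by $\sqrt m$. Then $B_iB_j^*=I$ on $e$, and on
all other edges $B_iB_j^*$ has entries in $\{0,\pm1/m\}$. Now take the tensor
product over all $e$. All the matrices $B_iB_j^*$ have the same Frobenius norm.

(b) Let $q$ be a large even power of $p$. Let $\psi(x)=\zeta^{\operatorname{Tr}x}$
on $\F_q$, and let $\chi$ be the quadratic character. Then $\chi(-1)=1$, and the
Gauss sum $g=\sum\psi(x^2)=\pm\sqrt q$ is rational. The matrices
$B_i=\big(\psi(a_ix^2+bx)/\sqrt q\big)_{b,x}$ are unitary, as are their Galois
conjugates. For $a_i\ne a_j$, the entries of $B_iB_j^*$ are
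$\chi(a_i-a_j)\,g/q$ times powers of $\zeta$. By Wilson's theorem we may
prescribe the signs $\chi(a_i-a_j)$.

(c) Let there be $k$ pairs. Take a large prime $q\equiv2k+1\pmod{4k}$, and let
$H\subset\F_q^*$ have index $2k$. Its order is odd, so its cosets can be listed
as $\pm C_1,\dots,\pm C_k$. Choose distinct $a_i\in\F_q$ with $a_j-a_i\in C_l$
whenever the oriented edge $(i,j)$ belongs to the $l$th pair.

Form the direct sum $N'$ of copies of $N$ indexed by $(h,b)\in H\times\F_q$, and
say that vertex $i$ of the copy $(h,b)$ lies over $ha_i+b$. The same number of
vertices lies over each $x\in\F_q$, and no edge joins two of them. If
$x'-x\in C_l$, exactly two edges run from the fibre of $x$ to that of $x'$. They
are copies of the two edges of the $l$th pair, and they have no common vertex.

The new vertices are the pairs $(x,\epsilon)$, where $\epsilon$ assigns a sign to
each vertex over $x$. The entry between $(x,\epsilon)$ and $(x',\epsilon')$ is
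$\sum\epsilon_v\epsilon'_{v'}N'_{vv'}$. The sign vectors form a tight frame, so
this matrix is admissible. Its entries for $x'-x\in C_l$ are
$\pm N_e\pm N_{e'}$, each choice of signs occurring equally often.
\end{proof}

\subsection{The parallelogram law}

Write $\mu\sim\mu'$ if $\mu'$ is obtained from $\mu\in\calS_+$ by finitely many
moves
\begin{equation}\label{eq:move}
 \mu_0+2t\big(\langle z\rangle+\langle z'\rangle\big)\ \longrightarrow\
 \mu_0+t\big(\langle z+z'\rangle+\langle z-z'\rangle\big),
 \qquad\mu_0\in\calS_+,\quad 0<t\in\Q .
\end{equation}
A move is undone by the move applied to $z+z'$ and $z-z'$. So $\sim$ is an
equivalence relation, compatible with sums and positive multiples.

\begin{lemma}\label{lem:moves}
If $\mu$ is proportional to the profile of an admissible matrix and
$\mu\sim\mu'$, then so is $\mu'$.
\end{lemma}

\begin{proof}
Consider one move; it is trivial unless $z,z'\ne0$. In a direct sum of copies of
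the matrix, choose two disjoint sets of edges that account for the terms
$2t\langle z\rangle$ and $2t\langle z'\rangle$. After
Lemma~\ref{lem:operations}(a) and a choice of orientations, their entries have
the form $\pm\zeta^amz$ and $\pm\zeta^amz'$, with a common integer $m$. The two
sets then have the same size.

Take the direct sum of two copies of each conjugate of this matrix by a diagonal
matrix of $p$th roots of unity. Now every exponent $a$ occurs equally often.
Pair the edges of the first set with edges of the second set having the same
$a$. Pair every other edge with its twin in the second copy. Then apply
Lemma~\ref{lem:operations}(c).
\end{proof}

Define a linear map on $\calS$ by
$\operatorname{cov}\langle z\rangle=\frac12(z\otimes\bar z+\bar z\otimes z)
\in V\otimes V\otimes\Q(\zeta)$. It sends the profile of an admissible matrix to
a positive rational multiple of $\Cov M$.

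\begin{lemma}\label{lem:connected}
If $\mu,\mu'\in\calS_+$ and
$\operatorname{cov}\mu=\operatorname{cov}\mu'=\Cov M$, then $\mu\sim\mu'$.
\end{lemma}

\begin{proof}
A linear functional on $\calS$ that is unchanged by moves is a function on
$V_\zeta$ obeying the parallelogram law. It is therefore a quadratic form over
$\Q$. Being $\zeta$-invariant, it is the trace of a Hermitian form, so it
factors through $\operatorname{cov}$. Hence $\mu-\mu'$ is a rational combination
of differences of the two sides of \eqref{eq:move}. This gives
\[
 \mu+\mu_0\sim\mu'+\mu_0\quad\text{for some }\mu_0\in\calS_+ .
\]

It remains to cancel $\mu_0$. Consider the $z$ such that
$\mu\sim\mu_1+t\langle z\rangle$ for some $t>0$ and $\mu_1\in\calS_+$. Averaging
two such relations and making a move, we see that these $z$ form a
$\Q(\zeta)$-subspace. It contains the vectors occurring in $\mu$ and their
conjugates, so it is all of $V_\zeta$. Thus $k\mu\sim\mu_0+\mu_2$, with
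$\mu_2\in\calS_+$, for all large $k$. It follows that $k\mu+\mu\sim k\mu+\mu'$,
and by induction $2k\mu\sim k\mu+k\mu'$. By symmetry,
$2k\mu'\sim k\mu+k\mu'$.
\end{proof}

\section{Proofs of the key results}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:average}}

\textbf{The first-order part.}
Let $r$ have the law $\beta_N^2$, with $\beta_N$ from
Lemma~\ref{lem:balanced}, and write $z=z(r)$. Since this list is balanced,
$\E z$ is zonal, and $(\E[\xi_1z],\E[\xi_2z])$ is polynomial and transforms under
rotations like $(w_1,w_2)$. In particular $\E[\xi\xi^T]$ is a positive multiple
of the identity. None of these quantities depends on $N$. Put
\[
 z'=\frac{\xi_1\E[\xi_1z]+\xi_2\E[\xi_2z]}{\E\,\xi_1^2},\qquad
 z''=z-z'\in\mm^2\times\mm^2 .
\]
Then $z'$ is polynomial, and
\[
 \E\,z\sq=\E\,(z')\sq+\E\,(z'')\sq,\qquad
 \E\,(z'')\sq=\begin{pmatrix}A_N&B\\B^T&C_N\end{pmatrix}.
\]
The kernel $B$ is independent of $N$, and is polynomial modulo $J^2$. The kernel
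$A_N$ is round, and its class modulo $J^3$ is independent of $N$. The ranges of
$A_N$ and $C_N$ are the intersections of $\mm^2$ with the spans of the $r^2$ and
of the $r^{-3}$, respectively.

Write $B=\sum g_i\otimes g'_i$ with $g_i\in\mm^2$. By Lemma~\ref{lem:span}(c),
there is $N_0$ for which every $(g_i,0)$ lies in the span of the values of
$z''$. Put $A=A_{N_0}$ and $C=C_{N_0}$. We claim that, for some rational
$\sigma\in(0,1)$,
\begin{equation}\label{eq:strict}
 \begin{pmatrix}\sigma A&B\\B^T&\sigma C\end{pmatrix}\succeq0 .
\end{equation}
Otherwise equality is attained in the Cauchy--Schwarz inequality. Then there are
real functionals $\phi,\psi$ such that $\phi(z''_1)=\psi(z''_2)$ is a nonzero
random variable. This forces $\phi(g_i)=0$ for all $i$, and so
$\E[\phi(z''_1)\psi(z''_2)]=(\phi\otimes\psi)(B)=0$, a contradiction.

\textbf{Uniform bounds.}
Let $\Theta=\sum f_i\otimes f_i$ be the expectation of $(u^{2\alpha}-1)\sq$
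under $\beta_N$, and let $W$ be the span of the $f_i$. The kernel $\Theta$ is
round, and its class modulo $J^3$ is independent of $N$. There is a constant $K$
such that, for any given $h\in\mm$, $g\in\mm^2$ and all large $N$,
\begin{equation}\label{eq:bounds}
\begin{aligned}
 \|h\|_2<t&\ \Longrightarrow\ h=\phi\cdot f\text{ for a rational vector }\phi
   \text{ with }|\phi|\le Kt,\\
 \|g\|_2<t&\ \Longrightarrow\ g\sq\preceq Kt^2A_N,\qquad\quad
 \|g\|_{-3}<t\ \Longrightarrow\ g\sq\preceq Kt^2C_N .
\end{aligned}
\end{equation}
To see this, expand the function as $\sum c_\alpha u^{a\alpha}$. Vanishing at
$o$ gives $\sum c_\alpha=0$, and vanishing to second order gives
$\sum c_\alpha\xi(\alpha)=0$. Now apply the Cauchy--Schwarz inequality, using
that $\beta_N$ and $\beta_N^2$ have coefficients at least $c^2R^{-2|\alpha|}$ on
$T_N$.

Let $\Xi_k=\sum_{n=2}^k16^n(w\cdot w')^n$, an invariant polynomial kernel. After
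increasing $K$, we have for each $k$ and all large $N$
\begin{equation}\label{eq:dominated}
 \Xi_k\preceq KA_N,\qquad \Xi_k\preceq KC_N,\qquad \Theta^2\preceq KA_N .
\end{equation}
The first two bounds follow from \eqref{eq:bounds} and Lemma~\ref{lem:taylor},
as $16\cdot3<10^2$. For the third, note that $\xi$ is additive. So
$(u^{2\alpha}-1)(u^{2\alpha'}-1)$ is the first component of
$z''(u^\alpha)+z''(u^{\alpha'})-z''(u^{\alpha+\alpha'})$. Moreover
$c\beta_N\le\beta_N^2$ coefficientwise.

Fix a positive rational $\tau\le(1-\sigma)/8K$.

\textbf{Polynomial approximation.}
By Lemma~\ref{lem:kernels}, $A$ is a polynomial plus a finite sum of terms
$g(w)g'(w')\Delta_i\Delta_j\Delta_k$. Likewise $B$ is a polynomial plus a finite
sum of terms
\begin{equation}\label{eq:term}
 h(w)\,\tilde h(w)\,g'(w')\,\Delta_i\Delta_j ,
\end{equation}
and $C$ is a sum of terms $g(w)g'(w')$. Here $g,g'\in\mm^2$ and
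$h,\tilde h\in\mm$. Lift these functions to $(w)^2\tO$ and $(w)\tO$
respectively, replace the lifts by Taylor polynomials of high order, and
symmetrize in the case of $A$ and $C$. We obtain polynomial kernels
$A^\circ,B^\circ,C^\circ$, and $A^\circ$ is round.

If the order is high enough, then for a suitable $k$
\[
 \Pi=\begin{pmatrix}\sigma A^\circ+\tau\Xi_k&B^\circ\\
   B^{\circ T}&\sigma C^\circ+\tau\Xi_k\end{pmatrix}\succeq0 .
\]
Indeed, \eqref{eq:strict} is a sum of squares, so it has a positive semidefinite
lift with factors in $(w)^2\tO$. This differs from the lift just used by terms
divisible by the equation of $X$ in $w$ or in $w'$. Truncating the cofactors of
those terms as well, we obtain polynomial lifts of
$(\sigma A^\circ,B^\circ,\sigma C^\circ)$ that converge to the semidefinite
lift. Their coefficient matrices in the basis $4^{|\bm|}w^{\bm}$, $|\bm|\ge2$,
converge in $\ell^2$, because Taylor coefficients are $O(2^{|\bm|})$. So these
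matrices are eventually $\succeq-\tau I$. Finally,
$\Xi_k\succeq\sum_{2\le|\bm|\le k}(4^{|\bm|}w^{\bm})\sq$.

Call a kernel \emph{absorbed by $H$} if it equals $f(w)^TH(w')f(w)$, with $H$
symmetric and $Hf=0$. A kernel in $W\otimes\calO$ that vanishes on the diagonal
has the form $F=a(w')\cdot f(w)$ with $a\cdot f=0$. For two such kernels,
\begin{equation}\label{eq:absorb}
 F\tilde F\,g'(w')\quad\text{is absorbed by}\quad
 \tfrac12\,g'\,(a\tilde a^T+\tilde aa^T).
\end{equation}
This applies to \eqref{eq:term}, with $F=h(w)\Delta_i$ and
$\tilde F=\tilde h(w)\Delta_j$.

The kernel $B-B^\circ$ is a sum of a fixed number of terms \eqref{eq:term}. By
Lemma~\ref{lem:taylor}, in each term one factor is as small as we like in the
relevant seminorm, and the others are bounded. Let $\varepsilon>0$. By
\eqref{eq:bounds}, if the order is high and then $N$ is large,
$(B-B^\circ)/\tau$ is absorbed by a matrix $H$, and
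\[
 \tau\Cov H\preceq\varepsilon C_N,\qquad
 \pm(A-A^\circ)\preceq\varepsilon A_N,\qquad
 \pm(C-C^\circ)\preceq\varepsilon C_N .
\]
Take $\varepsilon=(1-\sigma)/8$, and fix the order and $k$.

From now on, let $r$ have the law $\sigma\beta_{N_0}^2+(1-\sigma)\beta_N^2$.
Then
\begin{equation}\label{eq:static}
 \E\,z\sq=\E\,(z')\sq+\Pi+\tau\Cov(ff^T,H)
   +\begin{pmatrix}Q&0\\0&Q'\end{pmatrix},
\end{equation}
where, by \eqref{eq:dominated},
\begin{align*}
 Q&=(1-\sigma)A_N+\sigma(A-A^\circ)-\tau\Xi_k-\tau\Theta^2\succeq0,\\
 Q'&=(1-\sigma)C_N+\sigma(C-C^\circ)-\tau\Xi_k-\tau\Cov H
   \succeq\tfrac12(1-\sigma)C_N .
\end{align*}
The kernel $Q$ is round, and $Q(w,w)\in\lambda^2\Q[\lambda]$ is independent of
$N$.

\textbf{The inertial terms.}
To turn the last two terms of \eqref{eq:static} into covariances of models, we
must pay for the time derivatives in Lemma~\ref{lem:models}. These can be made
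small by moving slowly, but they have to be cancelled exactly. By
Lemma~\ref{lem:span}(b),
\begin{equation}\label{eq:W}
 \mm\cap\Lambda_{2N-O(1)}\subset W\subset\Lambda_{2N+O(1)},\qquad
 \mm^2\cap\Lambda_{20N}\subset\operatorname{range}C_N .
\end{equation}
Let $W^2$ be the span of the products of two elements of $W$.

\begin{lemma}\label{lem:inertia}
For large $N$, the range of $A_N$ lies in $W^2$. If
$b\in W^2\otimes\Lambda_{4N+O(1)}$ lies in $J^2$, then $\lambda(w')^3\,b$ is
absorbed by a matrix with entries in the range of $C_N$.
\end{lemma}

\begin{proof}
The range of $A_N$ lies in $W^2+(W\cap\mm^2)$. Since $\Lambda_{2j}=\Lambda_j^2$,
we have
\[
 \mm\cap\Lambda_{2j}\subset(\mm\cap\Lambda_j)+(\mm\cap\Lambda_j)^2 .
\]
By repeated halving, each element of $W\cap\mm^2$ is congruent modulo $W^2$ to
one of $\Lambda_1\cap\mm^2$. This fixed space lies in $W^2$ for large $N$.

For the second claim, a prime denotes evaluation at $w'$. The kernel
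$\lambda'^3b$ is a sum of terms $h\tilde h\,\lambda'^2g'$, with $h,\tilde h\in W$
and $g\in\lambda\Lambda_{4N+O(1)}$. From each we subtract
\[
 (h\lambda'-\lambda h')(\tilde h\lambda'-\lambda\tilde h')\,g',
\]
which is absorbed by \eqref{eq:absorb}. This leaves terms $\lambda^2g_1'$, and
terms $\lambda h\,g_2'$ with $h\in W$ and $g_2\in\lambda\Lambda_{6N+O(1)}$.

Telescoping a unit along a monotone path shows that $h\in\Lambda_j$ implies
$h-h'\in\sum_i\Delta_i\,\Lambda_{j+O(1)}\otimes\Lambda_{j+O(1)}$. Applying this
twice, we get for $h\in W$
\[
 h=h'+a'\cdot\Delta+\sum h_{ij}\Delta_i\Delta_j,\qquad
 h_{ij}\in\Lambda_{2N+O(1)}\otimes\Lambda_{4N+O(1)},
\]
where the components of $a$ lie in $\Lambda_{4N+O(1)}$. Since
$\lambda=|w|^2/2\delta$, the space $\lambda\Lambda_{2N+O(1)}$ is spanned by sums
of products of two elements of $\mm\cap\Lambda_{N+O(1)}$. So the terms quadratic
in $\Delta$ have the form \eqref{eq:term}, and by \eqref{eq:W} they are
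absorbed.

What remains has the form $\lambda\,(g_3'+v'\cdot\Delta)$, and it still lies in
$J^2$. Hence $g_3=0$, and $v$ is a multiple of the normal vector
$n=w-(0,0,\delta)$, which has constant length. But
$n'\cdot\Delta=-|\Delta|^2/2$, so this term is absorbed too. All the matrix
entries used lie in $\lambda\Lambda_{10N+O(1)}$, and we conclude by
\eqref{eq:W}.
\end{proof}

Choose $\rho=K_1\lambda(1+\lambda^{2K_1})$, with an integer $K_1$ independent of
$N$, so that the polynomial $\rho^2-Q(w,w)$ in $\lambda$ is nonnegative on $\R$.
By Landau's theorem \cite{Landau}, a nonnegative polynomial in $\Q[\lambda]$ is
a sum of squares in $\Q[\lambda]$. Write $Q=\sum g_i\otimes g_i$, and append
zonal polynomials to the vector $g$ so that $|g|=\rho$. Now fix a large $N$, and
put
\[
 \nu=\gamma\lambda^2\rho^2,\qquad 0<\gamma\in\Q .
\]
Take model (b) of Lemma~\ref{lem:models} for the vector $g$, with $\theta=0$,
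weighted by the inverse of its size. Take model (c) for the vector $f$, with a
rational vector $e$ and a matrix $H+H_1$, weighted by $\tau$.

Compare the sum of their covariances with $\tau\Cov(ff^T,H)$ plus the term $Q$
of \eqref{eq:static}, modulo $Z_0\otimes Z_0$. The upper left corners agree. In
the upper right corner, the excess is $\tau f(w)^TH_1(w')f(w)$ plus
\[
 b=\sum_ig_i\otimes\frac{\ddot g_i}{2\rho}+\tau f(w)^T\Omega_3(w')f(w)
 \ \in\ W^2\otimes\lambda^6\Lambda_{4N+O(1)} .
\]
By \eqref{eq:round}, the value of $b$ on the diagonal lies in
$\lambda^6\Q[\lambda]$, and its differential in $w$ there lies in
$\lambda^6\Q[\lambda]\,d\lambda$. Subtracting a zonal kernel
$\lambda\otimes c_1+\lambda^2\otimes c_2$, with $c_i\in\lambda^4\Q[\lambda]$, we
therefore obtain an element of $J^2$. By Lemma~\ref{lem:inertia}, we can choose
$H_1$, proportional to $\gamma^2$, so that the excess is zonal.

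In the lower right corner, the new functions are the entries of $H_1$,
$\Omega_3$, $2\omega\dot f/\lambda$, $\ddot g/2\rho$ and
$\omega(\dot g_ig_j-\dot g_jg_i)/\rho^2$. They lie in the range of $C_N$, by
Lemma~\ref{lem:inertia} and \eqref{eq:W}, and they are $O(\gamma)$. So for small
$\gamma$ the excess is $\preceq Q'/4$.

The trace of model (c) is $(|f|^2+\lambda^2,h)$, with $h$ in the range of $C_N$.
We cancel $h$ by adding the model $(0,-h/j)$ with weight $j\tau$. For large $j$
this contributes $\tau h\sq/j\preceq Q'/4$. What is left of $Q'$ is a sum of
squares, and we supply it by models (a) in pairs of opposite sign.

\textbf{Averaging.}
We have shown that $\E\,z\sq$ is congruent to $\E\,(z')\sq+\Pi$, which is a sum
of squares of polynomial pairs, plus a positive rational combination of
covariances of models whose weighted traces add up to a zonal pair. Average this
identity with a quadrature for $O(2)$ of high degree. By
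Lemma~\ref{lem:polynomial}, the polynomial part becomes such a combination as
well.

Clear denominators, and let $M$ be the direct sum of all the models, with their
multiplicities. The $r_k$ are the rotated and reflected units, repeated
according to their weights. They include some $\ell_s$ with $s$ off the axis,
which we take as $r_1$. \qed

\subsection{Proof of Theorem~\ref{thm:design}}

The $z_k$ and $c_l$ lie in $V$. Put $\hat z_j=\sum_kz_k\zeta^{jk}$, and
\[
 \mu=\frac1p\sum_{j=1}^{p-1}\langle\hat z_j\rangle+\sum_l\langle c_l\rangle .
\]
By Parseval's identity, $\operatorname{cov}\mu=\Cov M$. By
Lemmas~\ref{lem:moves} and~\ref{lem:connected}, some admissible matrix has
profile proportional to $\mu$. Each of its entries is then a rational multiple
of some $\zeta^a\hat z_j$ or $\zeta^ac_l$. By Lemma~\ref{lem:operations}(a) and
(b), followed by a scaling, there is an admissible $N$ whose nonzero entries are
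exactly of the form $\zeta^a\hat z_j$ or $\zeta^ac_l$.

Every element of $V_\zeta$ can be written uniquely as
$\sum_{b\in\Z/p}v_b\zeta^b$, with $v_b\in V$ and $\sum v_b=0$. Replace each
entry of $N$ by the circulant block $(v_{b-b'})_{b,b'}$, and call the result
$M'$. It is symmetric because $N$ is Hermitian. For the entry $\zeta^a\hat z_j$
we have $v_{jk+a}=z_k$, which gives (a). The discrete Fourier transform in each
block splits $M'$ into the $p-1$ Galois conjugates of $N$, together with a zero
matrix on the vectors that are constant on blocks. This gives (b). \qed

\subsection{Proof of Theorem~\ref{thm:main}}

\textbf{The linear system.}
Take $M$ and $r_k$ from Theorem~\ref{thm:average}. Append copies of the function
$1$ until the number of functions is an odd prime $p$. Let $L$ and $c_*$ be the
means of the $r_k^2$ and of the $r_k^{-3}$. They are zonal, and tend to $1$ at
$o$. The pairs
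\[
 z_k=(L-r_k^2,\ r_k^{-3}-c_*)
\]
sum to zero, and $\Cov M-\sum z_k\sq\in Z_0\otimes Z_0$.

This tensor and $\tr M$ involve only a finite-dimensional space $\calF_0$ of
zonal functions. Since these are semialgebraic, $\calF_0$ has a basis of
nonnegative germs $c$. Add to $M$ many copies of the models $(c,0)$ and $(0,c)$,
so that the tensor becomes positive definite on $\calF_0\times\calF_0$. Then add
many copies of the model $(0,0)$. Let $z_*$ be the mean of the diagonal entries
of the new $M$. The matrix $M-z_*I$ has trace zero, and its covariance is
$\Cov M-(\tr M)\sq/\operatorname{size}(M)$. If enough zeros were added, this has
the form $\sum z_k\sq+\sum c_l\sq$ with all $c_l$ zonal.

Apply Theorem~\ref{thm:design} to $M-z_*I$. Let $P$ be the orthogonal projection
onto the vectors with zero sum over each block, and put
\[
 (Y,\Omega)=M'+\kappa z_*P=\kappa\,U(M\otimes I)U^*+\kappa z_*(P-UU^*).
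\]
Up to the factor $\kappa$, this real matrix is unitarily conjugate to a direct
sum of copies of the models $M$, $z_*$ and $0$. Apply the unitary matrix to the
vectors of these models, and regard the resulting complex vectors as real ones.
After rescaling lengths and time by $\sqrt\kappa$, we obtain vectors $y_i(t)$
with
\begin{equation}\label{eq:linear}
 2\,y_i\cdot y_j=Y_{ij},\qquad
 \ddot y_i=\sum_j\Omega_{ij}y_j-\kappa\omega^2y_i ,
\end{equation}
where all functions are evaluated at $w(\sqrt\kappa\,t)$. The $y_i$ sum to zero
over each block, and the diagonal entries of $(Y,\Omega)$ are equal and zonal.

Call a block \emph{Newtonian} if its rows are permutations of $(z_k)$. All other
blocks are zonal. There is at least one Newtonian block, because the entries of
$M'$ span $V$, which contains the non-zonal pair $z_1$.

Finally, replace the system by the direct sum of two copies of itself. Let $n_1$
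be the resulting number of indices.

\textbf{The clusters.}
Let $c>1$ be a constant. We define a symmetric matrix $(c_{ij})$ that is
constant on blocks. It equals $c_*$ on Newtonian blocks. It equals
$c+(c-c_*)k$ on the block joining a group of $p$ indices to its twin in the
other copy, where $k$ is the number of Newtonian blocks in its row. It equals
$c$ elsewhere. Put $\varphi_{ij}=\Omega_{ij}+c_{ij}$. All the $\varphi_{ii}$ are
equal, and every row of $\varphi$ sums to $cn_1$. Hence
\begin{equation}\label{eq:laplace}
 \sum_{j\ne i}\varphi_{ij}(y_j-y_i)=\sum_j\Omega_{ij}y_j-cn_1y_i .
\end{equation}
In a Newtonian block we have $\varphi_{ij}=(L-Y_{ij})^{-3/2}$, which is Newton's
law.

Let $E$ be the set of the remaining pairs $e=\{i,j\}$, $i\ne j$. For these,
$Y_{ij}$ and $\varphi_{ij}$ are constant in time. Put $g=(L-Y_{ii})/|E|$. If $c$
is close to $1$, and then $\lambda$ is small, the intermediate value theorem
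gives $\eta_e\in(0,g)$ with
\begin{equation}\label{eq:eta}
 \tfrac12(L-Y_{ij}-\eta_e)^{-3/2}+\tfrac12(L-Y_{ij}+\eta_e)^{-3/2}=\varphi_{ij},
\end{equation}
both brackets being positive. Fix such a $\lambda$, with $\nu\ne0$ and
$\kappa\omega^2>cn_1$. Let $\psi_e$ be the first term on the left of
\eqref{eq:eta} minus the second.

For each index $i$ and each $\epsilon\in\{\pm1\}^E$, place a body of mass
$2^{-|E|}$ at
\[
 q_{i,\epsilon}=y_i+\sum_{e\in E}\epsilon_e\,a_{i,e}.
\]
The vectors $a_{i,e}(t)$ lie in a space orthogonal to that of the $y_j$. They
satisfy $2|a_{i,e}|^2=g$, and $2a_{i,e}\cdot a_{j,e}=\eta_e$ if $e=\{i,j\}$. All
their other inner products vanish. Then $2|q_{i,\epsilon}|^2=L$, and the bodies
with the same $i$ form a cube. The squared distance between $q_{i,\epsilon}$ and
$q_{j,\epsilon'}$ is $L-Y_{ij}=r_k^2$ in a Newtonian block, and is
$L-Y_{ij}-\epsilon_e\epsilon'_e\eta_e$ if $e=\{i,j\}\in E$.

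Add $n_2$ further bodies of the same mass. Place them at the vertices of a
regular polygon of radius $b$, centered at the origin in a new orthogonal plane.
They give each $q_{i,\epsilon}$ the acceleration $-k_0q_{i,\epsilon}$, where
\[
 k_0=n_22^{-|E|}(b^2+L/2)^{-3/2}.
\]
For every large $n_2$ we can choose $b>0$ so that $k_0=\kappa\omega^2-cn_1$.

\textbf{Newton's equations.}
For $i\ne j$, the mean over $\epsilon'$ of
$|q_{i,\epsilon}-q_{j,\epsilon'}|^{-3}$ is $\varphi_{ij}$. Its mean against
$\epsilon'_e$ is $\epsilon_e\psi_e$ if $e=\{i,j\}$, and is zero otherwise. The
gravitational acceleration of $q_{i,\epsilon}$ is therefore
\[
 \sum_{j\ne i}\varphi_{ij}(y_j-y_i)-k_0y_i
 \;-\;k_1\sum_{e\in E}\epsilon_ea_{i,e}
 \;+\sum_{e=\{i,j\}\in E}\epsilon_e\psi_ea_{j,e}.
\]
Here $k_1$ is the sum of $k_0$, of $\sum_{j\ne i}\varphi_{ij}$, and of a
positive constant coming from the attraction of the cube on its own vertex. It
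is independent of $i$ and $t$, and it exceeds every $|\psi_e|$.

By \eqref{eq:linear} and \eqref{eq:laplace}, the first two terms add up to
$\ddot y_i$. The other terms add up to $\sum\epsilon_e\ddot a_{i,e}$ if we move
the $a_{i,e}$ as follows, each rotation taking place in a plane of its own. For
$i\notin e$, the vector $a_{i,e}$ rotates uniformly with frequency $\sqrt{k_1}$.
For $e=\{i,j\}$, the vectors $a_{i,e}\pm a_{j,e}$ have squared lengths
$g\pm\eta_e$ and rotate with frequencies $\sqrt{k_1\mp\psi_e}$. These motions
have the required inner products at all times.

A vertex of the polygon is at the same constant distance from all the
$q_{i,\epsilon}$, and these sum to zero. So it feels a radial attraction of
constant size, and the polygon can rotate uniformly.

We have constructed a solution of \eqref{eq:newton} for $n=n_12^{|E|}+n_2$ equal
masses, in a dimension that does not depend on $n_2$. It is defined for all time
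and has no collisions. The center of mass is the origin, and every body stays at
a constant distance from it. So the moment of inertia is constant. The mutual
distances are periodic, and they include the nonconstant function
$r_1(w(\sqrt\kappa\,t))$. \qed

\section{Conclusions and future work}

A constant moment of inertia does not characterize the relative equilibria of
the Newtonian $n$-body problem in all dimensions. This remains so when the
masses are equal and each body keeps its distance from the center of mass. In
particular, Moeckel's theorem for three bodies in $\R^d$ does not extend to all
$n$, and a proof of Saari's conjecture for all $n$ in the plane or in space must
use the dimension.

Our construction needs many orthogonal directions, and gives no information for
$d=2$ or $d=3$. The smallest $d$ and the smallest $n$ for which the conjecture
fails are unknown. An explicit example of moderate size would be a natural next
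step.

\appendix

\section{Spanning properties of the units}\label{app:units}

Here we prove Lemma~\ref{lem:span}, and the algebraic fact used in
Lemma~\ref{lem:balanced}. We use repeatedly that a polynomial identity in $s$ of
degree at most $7$ holds everywhere if it holds on $S$. In particular, let
$a,a'\in\{2,-3,-1,4\}$ and $w,w'\in\C^3$. Unique factorization gives
\begin{equation}\label{eq:separate}
 \ell_s(w)^a=\ell_s(w')^{a'}\ \text{ for all }s\in S
 \quad\Longrightarrow\quad (a,w)=(a',w')\ \text{ or }\ w=w'=0 .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:span}]
(a) We may assume $a>0$. The powers $\ell_s^a$ span the polynomials of degree at
most $a$. So the span of the $u^{a\alpha}$ is a ring containing every
$\ell_{s'}\ell_s^{a-1}/\ell_s^a=\ell_{s'}/\ell_s$. These quotients generate
$\tO$.

(b) Let $S$ contain $m$ copies of $S_0$, and take $\alpha\in T_j$. Suppose that
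the $\ell_s$ with $\alpha_s<0$ span all affine functions. Then we expand one
factor of the numerator of $u^\alpha$ in terms of them, and cancel. This lowers
$|\alpha|$ and stays in $T_j$.

So we may assume that the points $s$ with $\alpha_s<0$ are coplanar. There are
then at most $3m+1$ of them, and the numerator has at most $(3m+1)j$ factors.
The $\ell_s$ contain $30m$ disjoint bases of the affine functions. Expand the
factors of the numerator in these bases in turn. We conclude that $\Lambda_j$ is
spanned by units with
\[
 -j\le\alpha_s\le j/7+1\quad\text{for all }s .
\]
Write $\alpha=a\alpha'+\alpha''$ with $\alpha''$ bounded, and expand
$u^{\alpha''}$ by (a). The exponents obtained lie in $T_{j/2+O(1)}$ for $a=2$,
and in $T_{j/21+O(1)}$ for $a=-3$.

(c) The span is a subring of $\calO\times\calO$ that projects onto both factors.
So the $g$ for which $(g,0)$ belongs to it form an ideal $\mathfrak b$. A
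complex zero $w$ of $\mathfrak b$ defines a character of the subring that
factors through the second projection. Thus $\ell_s(w)^2=\ell_s(w')^{-3}$ for
some $w'$ and all $s$, and $w=0$ by \eqref{eq:separate}.

Let $h$ be a linear form. Choose rational $a_s,b_s$ with $\sum a_s\ell_s^3=h$
and $\sum b_s\ell_s^3=h^2$. Comparing the expansions of $\ell_s^3$ and
$\ell_s^{-2}$, we find
\[
 \sum a_s\ell_s^{-2}\in-\tfrac23h+\mm^4,\qquad
 \sum b_s\ell_s^{-2}\in h^2+\mm^4 .
\]
Subtract the square of the first pair from the second. This shows that
$\mathfrak b$ contains an element of $\frac59h^2+\mm^3$. The squares $h^2$
generate $\mm^2$, so $\mathfrak b\supset\mm^2$ by Nakayama's lemma.
\end{proof}

\begin{lemma}\label{lem:conductor}
There is $k$ such that $w^{\bm}\calD\subset\pi(\calL)$ whenever $|\bm|=k$.
\end{lemma}

\begin{proof}
We may extend scalars to $\C$. Since $\calD$ is a finite $\calL$-module, $\pi$
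defines a finite morphism from $\operatorname{Spec}\calD$ to the torus
$\operatorname{Spec}\calL$. A point of the source is a pair $(a,w)$, where $a$
is one of the four exponents in \eqref{eq:data}. If $w\ne0$, this point is alone
in its fibre, by \eqref{eq:separate}.

The morphism is also injective on the tangent space at such a point. A tangent
vector consists of $v\in\C^3$, together with $v'\in\C^2\times\{0\}$ if $a=2,-3$,
or a quadratic form $T$ if $a=4$. For $a=-1$ put $v'=0$. If the vector is in the
kernel, then for all $s$
\[
 a\,(s\cdot v)+(s\cdot v')(1-s\cdot w)=0,\qquad\text{respectively}\qquad
 4(s\cdot v)(1-s\cdot w)+T(s)=0 .
\]
Comparing the terms of degrees one and two in $s$ shows that the vector is zero.

By Nakayama's lemma, the finite module $\calD/\pi(\calL)$ is supported at the
identity of the torus. Its annihilator in $\pi(\calL)$ is an ideal of $\calD$,
and all the zeros of this ideal have $w=0$. So it contains a power of the ideal
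$(w_1,w_2,w_3)\calD$.
\end{proof}

\end{document}
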